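\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\law}{\stackrel{\mathrm{law}}{\Longrightarrow}}
\newcommand{\qed}{\hfill$\square$\bigskip}

\begin{document}

\title{Limit laws for the number of sites missed\\ by a random walk on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U_t$ denote the number of sites of $(\Z/N\Z)^d$ that simple random walk has not visited by time $t$. We find the limit law of $U_t$ as $N\to\infty$. For $d\ge4$ it is normal, from times of order $N^d$ for as long as $EU_t\to\infty$. For $d=3$ it is an explicit weighted sum of centered $\chi^2$ variables up to one third of the cover time, and normal afterwards. We locate the window in which this change occurs. For $d=2$, at every fraction $0<\alpha<1$ of the cover time, the unvisited set converges to the Gaussian multiplicative chaos of the zero-average free field.
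\end{abstract}

\section{Introduction}

Let $\{L^x_t\}$ denote the local time of simple random walk on $\T_N=(\Z/N\Z)^d$, with jump rate one and a uniform starting point. Let
\[
\cU_t=\{x:L^x_t=0\},\qquad U_t=|\cU_t|,\qquad n=N^d .
\]
The law of $U_t$ is the same for any starting point. With $\lambda_k=d^{-1}\sum_j(1-\cos(2\pi k_j/N))$, set
\begin{equation}
G(x)=\frac1n\sum_{k\in\T_N\setminus0}\frac{e^{2\pi ik\cdot x/N}}{\lambda_k},\qquad g=G(0),\qquad \Ga=\frac Gg .
\end{equation}
The time $t$ will depend on $N$, and we measure it by
\begin{equation}
u=\frac t{gn},\qquad p=e^{-u}.
\end{equation}
Then $U_t$ is roughly $np$, and the cover time corresponds to $u\sim\log n$. Throughout, $\eta$ and $\eta_k$ are independent standard normal variables.

On $\Z^d$ the fluctuations of the range are classical, see \cite{JP,LG}. On the torus they were studied in the physics literature \cite{BH}, and Dey and Kim \cite{DK} found the variance.

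\begin{theorem}[\cite{DK}]\label{DKthm}
Let $d\ge3$ and run the lazy discrete time walk for a number of steps proportional to $n$. The variance of the number of missed sites, divided by $N^4$ if $d=3$, by $N^4\log N$ if $d=4$, and by $N^d$ if $d\ge5$, converges to a positive constant.
\end{theorem}

They leave the limit law open. We obtain it in their regime and at all later times for which many sites remain, that is, whenever
\begin{equation}\label{regime}
\liminf_{N\to\infty}u>0\qquad\text{and}\qquad np\to\infty .
\end{equation}

\begin{theorem}\label{high}
Let $d\ge4$ and assume \eqref{regime}. Then
\[
\frac{U_t-np}{\sigma}\law\eta,
\]
with convergence of all moments, where
\begin{equation}\label{sigma}
\sigma^2=np^2\sum_{x\in\T_N}\Big\{\exp\Big(\frac{2u\Ga(x)}{1+\Ga(x)}\Big)-1-2u\Ga(x)(1-\Ga(x))\Big\}.
\end{equation}
\end{theorem}

\begin{theorem}\label{three}
Let $d=3$ and assume \eqref{regime}. Set
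\[
\theta_N=\frac{u\sqrt{pN}}g,\qquad W=\frac3{2\pi^2}\sum_{k\in\Z^3\setminus0}\frac{\eta_k^2-1}{k\cdot k}.
\]
Then, with convergence of all moments,
\begin{align*}
\frac{U_t-np}{g^{-1}upN^2}&\law W&&\text{if }\theta_N\to\infty,\\
\frac{U_t-np}{\sqrt{np}}&\law\eta+\theta W&&\text{if }\theta_N\to\theta<\infty .
\end{align*}
\end{theorem}

The third cumulant of $W$ is positive, so $W$ is not normal. If $u=\log N+2\log\log N+r$, then $\theta_N\sim e^{-r/2}/g$. Thus in three dimensions the fluctuations become normal at one third of the cover time, in a window of width $N^3$.

The results carry over to partial cover times and to discrete time.

\begin{corollary}\label{cor}
Let $d\ge3$ and assume \eqref{regime}.

(i) Let $S(j)=\inf\{t':U_{t'}\le j\}$. The limits in law in Theorems \ref{high} and \ref{three} hold with $U_t-np$ replaced by $p(S(np)-t)/g$.

(ii) They also hold for the number of sites missed in $\lfloor t/(1-\chi)\rfloor$ steps of the discrete time walk with holding probability $\chi\in[0,1)$, provided $\sigma^2$ is replaced by $\sigma^2-(1-\chi)np^2u/g$.
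\end{corollary}

For $d=2$ we describe the whole set $\cU_t$. Let $\varphi$ be the centered Gaussian field on the unit torus $\T^d$ with covariance
\[
\cG(\xi)=\sum_{k\in\Z^d\setminus0}\frac{d}{2\pi^2\,k\cdot k}\,e^{2\pi ik\cdot\xi},
\]
and let $\varphi_j$ be the part of its Fourier series with $|k|_\infty\le j$. The measures
\[
M_j(d\xi)=\exp\big(\gamma\varphi_j(\xi)-\tfrac12\gamma^2E\varphi_j(\xi)^2\big)\,d\xi
\]
form a martingale. Its almost sure weak limit $M$ is Kahane's multiplicative chaos \cite{K}. For real trigonometric polynomials $f$ of mean zero, put
\[
\varphi_N(f)=-\frac1{\sqrt{2tn}}\sum_xf(x/N)L^x_t,\qquad\text{and let}\qquad \mu_N=\frac1{np}\sum_{x\in\cU_t}\delta_{x/N}.
\]

\begin{theorem}\label{two}
Let $d=2$, $u/\log n\to\alpha\in(0,1)$ and $\gamma=\sqrt{2\pi\alpha}$. Then
\[
(\varphi_N,\mu_N)\law(\varphi,M),
\]
in finite dimensional distributions for the field and in the weak topology for the measure. In particular $U_t/np\law M(\T^2)$.
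\end{theorem}

For $d\ge3$, Belius \cite{Be} treats the last stage of the covering, where $np$ is bounded. At large enough fractions of the cover time, $\cU_t$ is close to an independent field \cite{MS,PRS}, which accounts for the normal limit at those times. For $d=2$, Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that $U_t=n^{1-\alpha+o(1)}$. Abe and Biskup \cite{AB} and Abe, Biskup and Lee \cite{ABL} obtained chaos limits in planar domains with wired boundary, using the second Ray--Knight theorem at the boundary vertex. To our knowledge, no limit law for $U_t$ was known in the regime of Theorem \ref{DKthm}, or on the two dimensional torus.

Theorems \ref{high} and \ref{three} are proved by the method that Rosen \cite{R}, building on \cite{CLMR}, used for the third integrated moment of Brownian local time increments. He expands moments by Kac's formula at an exponential time and subtracts local time terms, so that the contributions which are too large cancel. What survives is indexed by pairings. One of his subtractions is a constant, written as an integral of the local time. We write zero in this way:
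\begin{equation}\label{Y}
U_t-np=\sum_xY_x,\qquad Y_x=1_{\{L^x_t=0\}}-p+p\Big(\frac{L^x_t}g-u\Big).
\end{equation}
The last term sums to zero, but it lowers the correlation between distant sites from order $\Ga$ to order $\Ga^2$. Since $1_{\{L^x_t=0\}}$ is not a polynomial, we cannot follow the cancellation term by term. Instead we sum Kac's series, and find that $Y_x$ acts on the sum as a second order Taylor remainder. Cauchy's estimate then controls all moments. For $d\ge4$ only pairings survive, while for $d=3$ cycles of every length survive as well.

Section \ref{est} lists estimates on the potential density, which are proved in Section \ref{estproof}. Section \ref{main} reduces Theorems \ref{high} and \ref{three} to a moment formula, Lemma \ref{mom}, and proves the corollary. Kac's series is summed in Section \ref{kac}, and Lemma \ref{mom} is proved in Section \ref{momproof}. Theorem \ref{two} is proved in Sections \ref{plane}--\ref{fracproof}.

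Three further devices are borrowed. Approximating hitting probabilities by a principal eigenvalue is standard, see \cite{AlB}. Sums over nearest neighbor graphs are used to bound moments in \cite{JSW}. For $d=2$, the tilting in Section \ref{fracproof} is a form of the removal of thick points in \cite{Ber}, and the identification of the limit is in the spirit of \cite{S}.

We do not treat $u\to0$, nor $\alpha\in\{0,1\}$ in the plane. Formula \eqref{sigma} suggests a second transition in three dimensions, at much shorter times.

\begin{conjecture}
Let $d=3$ and $t=rN^2\log N$ with $r>0$ fixed. Then
\[
\frac{g^2(U_t-EU_t)}{N\log N}\law\frac{\sqrt{27r}}\pi\,\eta+rW .
\]
\end{conjecture}

\section{Estimates for the potential density of the walk}\label{est}

Let $-\cL$ be the generator of the walk and $\beta=\min_{k\ne0}\lambda_k\asymp N^{-2}$. We write $|x|$ for the sup distance from $x$ to $0$ on the torus. The $\zeta$-potential density is $(n\zeta)^{-1}+G_\zeta(x)$, where
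\[
G_\zeta(x)=\frac1n\sum_{k\ne0}\frac{e^{2\pi ik\cdot x/N}}{\lambda_k+\zeta}.
\]
We also use $G_\zeta$ and $\cG$ for the corresponding convolution operators. Set
\[
b=\sum_xG(x)^2=\frac1n\sum_{k\ne0}\lambda_k^{-2}.
\]

\begin{lemma}\label{G}
(a) $b$ is of order $N^2$, $N$, $\log N$ and $1$ for $d=2$, $d=3$, $d=4$ and $d\ge5$ respectively. Also $g\ge1-2/n$.

(b) For $d\ge3$,
\[
-CN^{2-d}\le G(x)\le C(1+|x|)^{2-d}.
\]
For $d=2$,
\[
G(x)=\frac2\pi\log\frac N{1+|x|}+O(1).
\]

(c) For $d=2,3$ and $\delta>0$, $N^{d-2}G(x)-\cG(x/N)\to0$ uniformly on $|x|\ge\delta N$.

(d) If $\operatorname{Re}\zeta\ge-\beta/2$ and $|\zeta|\le3$, then $|G_\zeta(x)|\le2g$ and $|\partial_\zeta G_\zeta(x)|\le4b$. Moreover, for complex $f$ supported on at most $m<N$ sites,
\[
\operatorname{Re}\langle f,G_\zeta f\rangle\ge c_m\|f\|_2^2 .
\]
\end{lemma}

For $d\ge3$, taking $f=\delta_0\pm\delta_x$ in (d) gives
\begin{equation}\label{gapGa}
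|\Ga(x)|\le1-c\qquad\text{for }x\ne0 .
\end{equation}

In Sections \ref{main}--\ref{momproof} we assume that $d\ge3$, that \eqref{regime} holds, and that $N$ is large. In particular $u\le\log n$. Constants may depend on $d$, on the order $m$ of the moment, and on the lower bound for $u$.

\section{Proof of Theorems \ref{high} and \ref{three}}\label{main}

Both theorems follow from the next lemma. Let
\[
s^2=np+np^2u^2b .
\]

\begin{lemma}\label{mom}
For each integer $m\ge1$,
\[
E(U_t-np)^m=o(s^m)+\begin{cases}\sigma^mE\eta^m&\text{if }d\ge4,\\[1mm]
E\big(\sqrt{np}\,\eta+g^{-1}upN^2W\big)^m&\text{if }d=3.\end{cases}
\]
\end{lemma}

\noindent{\bf Proof of Theorems \ref{high} and \ref{three}.}
We first check that $\sigma\asymp s$. With $a(x)=2u\Ga(x)/(1+\Ga(x))$ we have
\begin{equation}\label{C}
\sigma^2=n\sum_x\cC(x),\qquad \cC=p^2\big(e^a-1-a+a\Ga^2\big).
\end{equation}
Using \eqref{gapGa},
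\begin{equation}\label{Cbd}
\begin{gathered}
\cC(0)=p-p^2,\qquad |\cC(x)|\le Cp^{1+c}\ \text{ if }x\ne0,\\
|\cC(x)|\le Cp^2u^2\Ga(x)^2\ \text{ if }u|\Ga(x)|\le1 .
\end{gathered}
\end{equation}
At most $Cu^3$ sites have $u|\Ga(x)|>1$, so $\sigma\le Cs$.

For the lower bound, Lemma \ref{G}(b) shows that $a\ge-1$, and that the negative terms $a\Ga^2$ contribute $O(np^2uN^{6-2d})=o(s^2)$ to $\sigma^2$. The term $a\Ga^2$ equals $u$ at $x=0$. Also $e^a-1-a$ is at least $cu^2\Ga^2$ everywhere and at least $c/p$ at $x=0$. Hence
\begin{equation}\label{lower}
\sigma^2-np^2u\ge cs^2 .
\end{equation}
For $d=3$ we have $s\asymp\sqrt{np}+upN^2$. Since $\eta$ and $W$ have finite Laplace transforms near zero, all the limits are determined by their moments, and Lemma \ref{mom} gives the theorems.\qed

\noindent{\bf Proof of Corollary \ref{cor}.}
Passing to a subsequence, we may assume that $(U_t-np)/s\law Z$. The law of $Z$ is continuous. Put $w=gs/p$. Replacing $t$ by $t+yw$ changes $u$ by $ys/np=o(1)$. It therefore changes $np$ by $-ys+o(s)$, and changes $s$, $\sigma$ and $\theta_N$ by factors $1+o(1)$. So for $j=np+xs$,
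\[
P(S(j)\le t+yw)=P(U_{t+yw}\le j)\to P(Z\le x+y).
\]
With $x=0$ this is (i).

Let $J$ be the number of jumps made by time $S(j)$. Since $w=o(t)$, we have $J/t\to1$ in probability. Given $J$, the time $S(j)$ is a sum of $J$ independent variables with mean $1$ and variance $1$. Let $S'(j)$ be $1-\chi$ times the number of steps needed by the discrete walk. It is a sum of the same kind, with variance $\chi$.

We may assume that the bounded sequence $t/w^2=np^2u/(gs^2)$ has a limit $\rho$. Conditioning on $J$,
\[
Ee^{i\xi(S'(j)-t)/w}=e^{(1-\chi)\rho\xi^2/2}\,Ee^{i\xi(S(j)-t)/w}+o(1).
\]
If $d=3$, then $\rho=0$. If $d\ge4$, then $Z$ is normal and the factor lowers its variance by $(1-\chi)\rho$. The resulting variance is positive by \eqref{lower} and Lemma \ref{G}(a). Finally, the discrete walk misses at most $j$ sites exactly when $S'(j)\le t$. This gives (ii).\qed

\section{Moments at exponential times}\label{kac}

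Let $A$ be a set of at most $m$ sites. We parametrize exponentials by
\[
e_\om(L)=e^{-vL},\quad \om=\frac{gv}{1+gv},\qquad\text{and}\qquad e_1(L)=1_{\{L=0\}}.
\]
For $\om=(\om_x)_{x\in A}$, let $F(\om)=E\prod_{x\in A}e_{\om_x}(L^x_t)$.

Kac's moment formula \cite[Theorem 3.10.1]{MR} states that, at an independent exponential time of rate $\zeta$, the expectation of $L^{x_1}\cdots L^{x_k}$ is
\[
\sum_\pi\frac1{n\zeta}\prod_{j=2}^k\Big(\frac1{n\zeta}+G_\zeta(x_{\pi(j)}-x_{\pi(j-1)})\Big),
\]
where $\pi$ runs over all permutations. The first factor comes from the uniform starting point. Regard $G_\zeta$ as an $A\times A$ matrix and put $V=\operatorname{diag}(v_x)$. For small $V$ the exponential series sums to
\[
\zeta\int_0^\infty e^{-\zeta t}F\,dt=1-\frac1{n\zeta}\one^T\Big(V^{-1}+G_\zeta+\frac{\one\one^T}{n\zeta}\Big)^{-1}\one .
\]
Let $\Omega=\operatorname{diag}(\om_x)$ and $H_\zeta=G_\zeta/g-I$, so that $V^{-1}+G_\zeta=g(\Omega^{-1}+H_\zeta)$. The formula for a rank one perturbation of an inverse gives
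\begin{equation}\label{laplace}
\int_0^\infty e^{-\zeta t}F\,dt=\frac1{\zeta+K(\zeta)/gn},\qquad K(\zeta)=\one^T(I+\Omega H_\zeta)^{-1}\Omega\one .
\end{equation}
This is an identity of rational functions, and it extends to $\om_x=1$ by letting $v_x\to\infty$. The matrix $H_0$ has zero diagonal. Consecutive visits to one site, which are the bound variables of \cite{R}, have been absorbed into $\om$.

Let $z_*=\min(N^{(d-2)/2},n^{3/10})$. By Lemma \ref{G}(a),
\begin{equation}\label{small}
\frac{ub\,z_*^3\log n}n\to0\qquad\text{and}\qquad\frac{z_*\log n}n=o(\beta).
\end{equation}
Suppose that $y=K(-y/gn)$ has exactly one solution in the disc $|y|\le z_*\log n$, and that it is simple. We then put
\[
\Phi(\om)=\frac{e^{-uy}}{1+K'(-y/gn)/gn}.
\]
This is the residue of $e^{\zeta t}$ times \eqref{laplace} at $\zeta=-y/gn$.

For $B\subseteq A$, let $T_B=(I+\Omega_BH_{0,B})^{-1}\Omega_B$, where the subscript $B$ denotes restriction to $B$.

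\begin{lemma}\label{block}
Given $C_0$ there is $\kappa_0>0$ with the following property. Let $A$ be split into blocks $B$, with numbers $1\le z_B\le C_0z_*$. Suppose that $\|T_B\|\le C_0z_B$ for each block, and that
\[
uz_Bz_{B'}|\Ga(x-x')|\le\kappa\le\kappa_0\qquad\text{for }x\in B,\ x'\in B'\ne B .
\]
Then $\Phi$ is defined and analytic near $\om$, and uniformly in these data,
\[
\Phi(\om)=\big(1+O(\kappa)+o(1)\big)\prod_B\exp(-u\one^TT_B\one).
\]
\end{lemma}

\noindent{\bf Proof.}
Let $T$, $D$ and $Z$ be block diagonal, with blocks $T_B$, $H_{0,B}$ and $z_BI$. Put $\Delta=H_\zeta-D$ and $\widehat T=Z^{-1}T$. Then
\[
(I+\Omega H_\zeta)^{-1}\Omega=(I+T\Delta)^{-1}T,\qquad T\Delta=\widehat T(Z\Delta Z)Z^{-1}.
\]
For $\zeta=-y/gn$ with $y$ in the disc, Lemma \ref{G}(d) and \eqref{small} give
\[
\|Z\Delta Z\|\le C(\kappa+o(1))/u .
\]
In the product $(T\Delta)^kT$ with $k\ge1$, the last factor $Z^{-1}$ cancels against $T=Z\widehat T$. Hence $\|(T\Delta)^kT\|\le C(C\|Z\Delta Z\|)^k$. If $\kappa_0$ is small, the Neumann series converges and
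\[
K(\zeta)=\sum_B\one^TT_B\one+\frac{O(\kappa)+o(1)}u .
\]
In particular $|K|\le Cz_*$. Rouch\'e's theorem gives a unique solution $y$, which is simple and hence analytic in $\om$.

Finally, $K'=-\one^TQH'_\zeta Q\one$ with $Q=(I+T\Delta)^{-1}T$ and $\|Q\|\le Cz_*$. So $K'/gn=O(bz_*^2/n)=o(1)$.\qed

We now return to a fixed time. Fix a small $\ep>0$. Call $\om$ \emph{admissible} if for each $x$ either $\om_x=1$ or $|\om_x|\le\ep/u$. Write $S=\{x:\om_x=1\}$ and
\[
\capa(S)=\one^T\Ga_S^{-1}\one=\sup_f\Big(2\sum_xf(x)-\langle f,\Ga f\rangle\Big),
\]
where the supremum is over real $f$ supported in $S$. This quantity increases with $S$. It equals $0$ for the empty set, $1$ for one site, and $2/(1+\Ga(x-x'))\ge1+c$ for two sites.

\begin{lemma}\label{fixed}
If $\ep$ is small enough, then for all admissible $\om$,
\[
\|T_A\|\le C_0,\qquad\one^TT_A\one=\capa(S)+O(1/u),\qquad F(\om)=\Phi(\om)+O(e^{-cN}),
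\]
where $C_0$ does not depend on $\ep$.
\end{lemma}

\noindent{\bf Proof.}
Let $\zeta$ lie in the rectangle $\mathcal R=[-\beta/2,2]+i[-2,2]$. When $\om=1_S$, the matrix $I+\Omega H_\zeta$ is block triangular, with diagonal blocks $G_{\zeta,S}/g$ and $I$. By Lemma \ref{G}(d) its inverse is uniformly bounded. A general admissible $\om$ changes the matrix by $O(\ep/u)$. This proves the first two assertions, and shows that $K$ is analytic and bounded on $\mathcal R$.

By the Feynman--Kac formula, $F=n^{-1}\langle\one,e^{-t\mathcal H}\one\rangle$, where $\mathcal H$ is the restriction of $\cL+V$ to the complement of $S$. Since $|v_x|\le1$ off $S$, the numerical range of $-\mathcal H$ lies in $[-3,1]+i[-1,1]$. So $F$ is the contour integral of $(2\pi i)^{-1}e^{\zeta t}$ times \eqref{laplace} around $[-4,2]+i[-2,2]$, and \eqref{laplace} is bounded by $1$ on this contour.

Move the right side of the contour to $\operatorname{Re}\zeta=-\beta/2$. Every pole in $\mathcal R$ has $|\zeta|\le C/n$. By Lemma \ref{block} with one block, there is exactly one such pole, and it contributes $\Phi$. On the new contour \eqref{laplace} is at most $C/\beta$. The remainder is therefore $O(\beta^{-1}e^{-\beta t/2})$, and $\beta t\ge cN$.\qed

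\section{Proof of Lemma \ref{mom}}\label{momproof}

By \eqref{Y},
\[
E(U_t-np)^m=\sum_{\mathbf x\in\T_N^m}E\prod_{i=1}^mY_{x_i}.
\]
Write $Y_x=e_1(L^x_t)+\ell(L^x_t)$ with $\ell(L)=p(L/g-u-1)$. Then
\[
Y_x^k=\big((1+\ell(0))^k-\ell(0)^k\big)e_1(L^x_t)+\ell(L^x_t)^k .
\]
Express the powers of $L$ by Cauchy's formula for $e^{-vL}$ on the circle $|gv|=\ep/2u$. This gives
\begin{equation}\label{nu}
Y_x^k=\int e_\om(L^x_t)\,\nu_k(d\om),
\end{equation}
where the complex measure $\nu_k$ has an atom of modulus at most $2$ at $\om=1$. The rest of $\nu_k$ lies in $|\om|\le\ep/u$ and has total variation at most $C(pu)^k$.

For analytic $f$ we have $\int f\,d\nu_1=f(1)-p(1+u)f(0)-pf'(0)$. Consequently
\begin{equation}\label{cancel}
\int e^{-u\om}J(\om)\,\nu_1(d\om)=p\big(J(1)-J(0)-J'(0)\big).
\end{equation}
This is the cancellation produced by the subtraction in \eqref{Y}. If $J$ is analytic on $|\om|\le z$ with $z\ge2$, then by Cauchy's estimate \eqref{cancel} is at most $2pz^{-2}\sup|J|$ in modulus.

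\subsection{A bound for every configuration}\label{every}

Let
\[
h(r)=(1+r)^{2-d}+n^{-3/5},\qquad R=(8u/\ep^2)^{1/(d-2)}.
\]
Then $|\Ga(x)|\le Ch(|x|)$, and $uh(r)\le\ep^2/4$ for $r>R$.

Given $\mathbf x$, join $i$ and $j$ if $|x_i-x_j|\le R$. An isolated index will be called \emph{free}, and a component with at least two indices will be called a \emph{cluster}. For free $i$, let
\[
\rho_i=\min_{j\ne i}|x_i-x_j|,\qquad z_i=\ep\,(uh(\rho_i))^{-1/2},
\]
with $\rho_1=N$ if $m=1$. Note that $2\le z_i\le Cz_*$. Give a cluster $B$ the weight $w_B=p$ if it occupies a single site, and $w_B=p^{1+c}$ otherwise, with $c>0$ small. We claim that
\begin{equation}\label{bound}
\Big|E\prod_iY_{x_i}\Big|\le C\,\mathcal M(\mathbf x),\qquad \mathcal M(\mathbf x)=\prod_{i\text{ free}}puh(\rho_i)\prod_{\text{clusters }B}w_B .
\end{equation}

Let $A$ be the set of occupied sites. By \eqref{nu}, the expectation is the integral of $F$ against a product of measures $\nu_k$, one for each site. By Lemma \ref{fixed} we may replace $F$ by $\Phi$. The error $O(e^{-cN})$ is $o(\mathcal M)$, because $\mathcal M\ge n^{-3m}$.

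Apply Lemma \ref{block}, taking as blocks the free sites, with $z_B=z_i$, and the site sets of the clusters, with $z_B=1$. For sites in different blocks,
\[
uh(|x-x'|)\le\ep^2/\max(z_B,z_{B'})^2 .
\]
So we can take $\kappa=C\ep^2$, and we fix $\ep$ so that this is at most $\kappa_0$. For a free site, $T_B=\om_i$. Hence, when $|\om_i|\le z_i$ for the free indices and the cluster variables are admissible,
\begin{equation}\label{Jbd}
\Big|\Phi(\om)\prod_{i\text{ free}}e^{u\om_i}\Big|\le C\prod_{\text{clusters }B}p^{\capa(S\cap B)} .
\end{equation}

By \eqref{cancel}, each free variable contributes a factor $Cpz_i^{-2}\le Cpuh(\rho_i)$. Next integrate \eqref{Jbd} over the variables of a cluster. If it has $k\ge2$ indices at one site, we get $C(p+(pu)^k)\le Cp$. If it has several sites, each site outside $S$ contributes at most $Cpu\le Cp^{3/4}$. In each of the cases $|S\cap B|=0$, $|S\cap B|=1$ and $|S\cap B|\ge2$, we get $Cp^{1+c}$. This proves \eqref{bound}.

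The same argument gives the following, which we use repeatedly.
\begin{itemize}
\item[($*$)] Replace $\Phi$ by a function that is analytic in the free variables and satisfies \eqref{Jbd} with an extra factor $\kappa$ on the right. Then its integral is $O(\kappa\mathcal M)$.
\end{itemize}

When $m=1$ there is one block, and $\Phi=e^{-u\om}(1+o(1))$. Since \eqref{cancel} vanishes for $J=1$, we get $nEY_0=o(npuh(N))=o(s)$. From now on $m\ge2$.

\subsection{Summation over configurations}\label{summ}

Let each free index point to its nearest neighbor, breaking ties by the smallest index. A cycle of pointers then has length two. Together with the links inside clusters, the pointers split the indices into components. Each component has one \emph{core}, which is either a cluster or a pair of free indices pointing to each other. Its remaining indices are \emph{attached} to the core by trees of pointers.

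Fix this combinatorial structure and sum $\mathcal M$ over positions, starting from the leaves. An attached index contributes at most
\begin{equation}\label{att}
pu\sum_xh(|x|)\le Cpu(N^2+n^{2/5}).
\end{equation}
This is $O(s)$ if $d=3$ and $o(s)$ if $d\ge4$, because $s\ge pu\sqrt{nb}$. A free pair contributes at most
\begin{equation}\label{pair}
np^2u^2\sum_xh(|x|)^2\le Cnp^2u^2b\le Cs^2 .
\end{equation}
A cluster with $k$ indices contributes at most
\begin{equation}\label{clus}
np+Cnp^{1+c}R^{d(k-1)}\le Cnp\le Cs^2 .
\end{equation}
Thus $\sum_{\mathbf x}\mathcal M(\mathbf x)\le Cs^m$. Since $s\to\infty$, configurations containing a cluster with $k\ge3$ contribute $o(s^m)$.

These bounds are invariant under separate translations of the components. So requiring two given components to come within distance $\delta N$ of each other gains a factor $C\delta^d$. Below, $\delta>0$ is small and fixed, and we let $\delta\to0$ after $N\to\infty$.

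\subsection{$d\ge4$: only pairings contribute}

By \eqref{att}, we need only consider configurations in which every component has two indices. In particular the odd moments are $o(s^m)$. In \eqref{pair}, the part of the sum with $|x|>\delta^2N$ is $o(b)$.

So, up to an error $(C\delta^d+o(1))s^m$, we may sum over the pairings of $\{1,\dots,m\}$ and over those $\mathbf x$ for which paired points are within distance $\delta^2N$, while all other distances are at least $\delta N$.

For such $\mathbf x$, apply Lemma \ref{block} with the pairs as blocks. A cluster has $z_B=1$, as before. For a free pair $\{i,j\}$ take $z_B=z_i=z_j$. On $|\om_i|,|\om_j|\le z_B$ we then have $\|T_B\|\le Cz_B$ and
\[
u(\one^TT_B\one-\om_i-\om_j)=O(1).
\]
In all cases $uz_B^2\le C(\delta^2N)^{d-2}$, so we may take $\kappa=C\delta^{d-2}$. By ($*$), replacing $\Phi$ by $\prod_B\exp(-u\one^TT_B\one)$ costs $(C\delta^{d-2}+o(1))\mathcal M(\mathbf x)$. The integral now factors over the pairs.

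Consider a pair at two distinct sites with difference $x$, and write $\Ga=\Ga(x)$. Then $\exp(-u\one^TT_B\one)=e^{-u\om_1-u\om_2}J$, where
\[
J(\om_1,\om_2)=\exp\Big(\frac{u\om_1\om_2\Ga\,(2-(\om_1+\om_2)\Ga)}{1-\om_1\om_2\Ga^2}\Big).
\]
Applying \eqref{cancel} in both variables gives
\[
p^2\big(e^{a(x)}-1-2u\Ga(2-\Ga)+2u\Ga\big)=\cC(x).
\]

For a pair at one site we need $\int e^{-u\om}\,\nu_2(d\om)$. The function $e^{-u\om}$ is the transform of a variable $L$ for which $P(L=0)=p$, and $L/g$ has mean $u$ and variance $2u$. The integral therefore equals
\begin{equation}\label{diag}
(p-p^2)-2p^2u+2p^2u=\cC(0).
\end{equation}

By \eqref{Cbd}, $|\cC(x)|\le C\mathcal M(0,x)$. So the restrictions on $\mathbf x$ can be removed again, at the same cost as before. Each pairing then contributes $\sigma^m$, by \eqref{C}. The number of pairings is $E\eta^m$, and this proves the lemma for $d\ge4$.

\subsection{$d=3$: pairings and cycles}

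Here $s^2\asymp np+p^2u^2N^4$. A cluster occupying more than one site contributes at most $Cnp^{1+c}u^C$. This is $o(s^2)$: along a subsequence with $u\to\infty$ it is $o(np)$, and along one with $u$ bounded we have $np=o(s^2)$. For the same reason $np^2=o(s^2)$. Restricting the sum in \eqref{att} or \eqref{pair} to $|x|<\delta N$ gains a factor $C\delta$.

So, up to an error $(C\delta+o(1))s^m$, we may sum over configurations of the following kind. There are $j$ pairs of coinciding points and $k=m-2j$ single points, and the $j+k$ occupied sites are at mutual distance at least $\delta N$. Label the single points $1,\dots,k$.

In Lemma \ref{block}, take each double site as a block with $z_B=1$. Take all the single sites together as one block, with $z_B=z=(N/u)^{1/2}$. Then $\kappa\le C_\delta uz/N\to0$. For the last block, on $|\om_i|\le z$, we have $\|T_B\|\le2z$ and
\[
-u\one^TT_B\one=-u\sum_i\om_i+u\sum_{i\ne l}\om_i\om_l\Ga(x_i-x_l)+O_\delta(uz^3/N^2).
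\]
The second term on the right is $O_\delta(1)$, and the third is $o(1)$.

Now integrate. Each double site gives $p-p^2$, by \eqref{diag}. In the single variables, \eqref{cancel} retains the Taylor coefficients that have degree at least two in every variable. By Cauchy's estimate, all of these except that of $\om_1^2\cdots\om_k^2$ contribute $O_\delta(z^{-2k-1})$ in total. Using Lemma \ref{G}(c), we obtain, uniformly,
\[
E\prod_iY_{x_i}=(p-p^2)^j\Big(\frac{pu}{gN}\Big)^k\big(Q_k(x_1/N,\dots,x_k/N)+o(1)\big).
\]
Here $Q_k(\xi)$ is the coefficient of $\om_1^2\cdots\om_k^2$ in $\exp\sum_{i\ne l}\om_i\om_l\cG(\xi_i-\xi_l)$. Explicitly,
\[
Q_k(\xi)=\sum_\pi2^{k-c(\pi)}\prod_{i=1}^k\cG(\xi_i-\xi_{\pi(i)}),
\]
where $\pi$ runs over the permutations without fixed points and $c(\pi)$ is the number of cycles.

Since $\cG\in L^2(\T^3)$, the function $Q_k$ is integrable. A cycle of length $l$ integrates to $2^{l-1}\operatorname{tr}\cG^l$, while the $l$-th cumulant of $W$ is $2^{l-1}(l-1)!\operatorname{tr}\cG^l$. Hence $\int Q_k=EW^k$.

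Sum over the positions, and let $N\to\infty$ and then $\delta\to0$. There are $\binom m{2j}E\eta^{2j}$ ways to choose the pairs, so
\[
E(U_t-np)^m=\sum_j\binom m{2j}E\eta^{2j}\,(np)^j\Big(\frac{upN^2}g\Big)^{m-2j}EW^{m-2j}+o(s^m).
\]
This is the assertion for $d=3$.\qed

\section{Proof of Theorem \ref{two}}\label{plane}

In Sections \ref{plane}--\ref{fracproof} we take $d=2$ and $u/\log n\to\alpha$. Then $2u/g\to\gamma^2$, and $\tau=t/n=ug$ is of order $g^2$. The high moments of the limit are infinite, so we work with two correlation functions and a fractional moment.

\begin{lemma}\label{corr}
Fix $\delta>0$, $m\in\{0,1,2\}$ and a real trigonometric polynomial $f$ of mean zero. Uniformly over sites $x_i=N\xi_i$ at mutual distance at least $\delta N$,
\begin{multline*}
p^{-m}E\big(e^{\varphi_N(f)};\,x_1,\dots,x_m\in\cU_t\big)\\
=\exp\Big(\tfrac12\langle f,\cG f\rangle+\gamma\sum_i\cG f(\xi_i)+\gamma^2\sum_{i<l}\cG(\xi_i-\xi_l)\Big)+o(1).
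\end{multline*}
\end{lemma}

\begin{lemma}\label{frac}
There are $q,c,C>0$ such that, for each $0<\delta\le1/8$ and all large $N$,
\[
E\int\mu_N(B(\xi,\delta))^q\,\mu_N(d\xi)\le C\delta^c .
\]
\end{lemma}

\noindent{\bf Proof of Theorem \ref{two}.}
By Lemma \ref{corr} with $m=0$, $\varphi_N$ converges to $\varphi$, together with all exponential moments. Covering $\T^2$ by small squares, we see from Lemma \ref{frac} that $E\mu_N(\T^2)^{1+q}$ is bounded. So the pairs $(\varphi_N,\mu_N)$ are tight. Let $(\varphi,\mu)$ be a limit point. By Lemma \ref{frac} and Fatou's lemma, $E\sum_\xi\mu(\{\xi\})^{1+q}\le C\delta^c$ for every small $\delta$. Thus $\mu$ has no atoms.

Let $w\ge0$ be continuous on $\T^2$, and let $f$ have frequencies $|k|_\infty\le j$. The variables $e^{\varphi_N(f)}\mu_N(w)$ are uniformly integrable. So Lemma \ref{corr} with $m=1$ gives
\[
Ee^{\varphi(f)}\mu(w)=Ee^{\varphi(f)}M_j(w).
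\]
Since Laplace transforms determine finite measures, $E(\mu(w)\mid\varphi_j)=M_j(w)$. Letting $j\to\infty$,
\begin{equation}\label{first}
E(\mu(w)\mid\varphi)=M(w).
\end{equation}

Next let $\psi\ge0$ be continuous on $\T^2\times\T^2$ and vanish near the diagonal. Let $\cG_j$ be the covariance of $\varphi_j$, and put
\[
Z_j=\iint\psi(\xi,\xi')\,e^{\gamma^2(\cG-\cG_j)(\xi-\xi')}\,M_j(d\xi)M_j(d\xi').
\]
For $f$ as above, Lemma \ref{corr} with $m=2$ says that
\[
Ee^{\varphi_N(f)}\mu_N^{\otimes2}(\psi)\to Ee^{\varphi(f)}Z_j .
\]
Hence the law of the Fourier modes $|k|_\infty\le j$ of $\varphi_N$, weighted by $\mu_N^{\otimes2}(\psi)$, converges weakly to the law of $\varphi_j$ weighted by $Z_j$. Fatou's lemma, applied with bounded continuous nonnegative functions of these modes, gives
\[
E(\mu^{\otimes2}(\psi)\mid\varphi_j)\le Z_j .
\]
A summation by parts in one coordinate of $k$ shows that $\cG_j\to\cG$ locally uniformly away from $0$. Therefore $Z_j\to M^{\otimes2}(\psi)$ almost surely, and
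\[
E(\mu^{\otimes2}(\psi)\mid\varphi)\le M^{\otimes2}(\psi).
\]

Now let $\psi$ increase to $w(\xi)w(\xi')1_{\{\xi\ne\xi'\}}$. Because $\mu$ has no atoms, we obtain $E(\mu(w)^2\mid\varphi)\le M(w)^2$. In view of \eqref{first}, the conditional variance of $\mu(w)$ is zero. So $\mu=M$.\qed

\section{Proof of Lemma \ref{corr}}

Let $v(x)=f(x/N)/(n\sqrt{2\tau})$. For large $N$ we have $\sum_xv(x)=0$ and $\|v\|_\infty\le C/ng$. Write $\|\cdot\|$ for the $L^2$ norm of the uniform probability measure.

The expectation in the lemma is $n^{-1}\langle\one,e^{-t\mathcal H}\one\rangle$, where $\mathcal H$ is $\cL+v$ with Dirichlet condition on $A=\{x_1,\dots,x_m\}$. Let $\lambda$ be the lowest eigenvalue of $\mathcal H$, and let $\psi\ge0$ be a corresponding eigenfunction with average $1$. By the min-max principle the other eigenvalues are at least $\beta/2$. Since $\beta t\asymp\log^2N$, the expectation equals
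\begin{equation}\label{spec}
\|\psi\|^{-2}e^{-\lambda t}+o(p^m).
\end{equation}

The matrix $G_A=(G(x_i-x_l))$ is $gI+O(1)$. Use the test function $1-\sum_i(G_A^{-1}\one)_iG(\cdot-x_i)$, which vanishes on $A$ and has energy $\one^TG_A^{-1}\one$. Together with $\lambda\ge-\|v\|_\infty$, it shows that $|\lambda|\le C/ng$. The Poincar\'e inequality then gives $\|\psi-1\|^2\le C\|\psi\|^2/g$, so $\|\psi\|\to1$.

Put $q_i=-\cL\psi(x_i)$. On the whole torus,
\[
\cL\psi=(\lambda-v)\psi-\sum_iq_i\delta_{x_i}.
\]
Applying $G$, and summing over $x$, we get
\begin{equation}\label{eig}
\psi=1+G[(\lambda-v)\psi]-\sum_iq_iG(\cdot-x_i),\qquad n\lambda=\sum_iq_i+\sum_xv(x)\psi(x).
\end{equation}
Since $b\asymp n$, we have $\|G(\cdot)\|\le C$ and $\|Gw\|_\infty\le Cn\|w\|$ for every $w$. So the second term in the formula for $\psi$ is $O(1/g)$ uniformly. Evaluating at the $x_i$ gives $q_i=O(1/g)$, and hence $\|\psi-1\|=O(1/g)$.

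As $G$ annihilates constants, it follows that uniformly
\[
\psi=1-Gv-\sum_iq_iG(\cdot-x_i)+O(g^{-2}).
\]
Evaluating at the $x_i$ once more,
\[
q_i=\frac1g-\frac{Gv(x_i)}g-\frac1{g^2}\sum_{l\ne i}G(x_i-x_l)+O(g^{-3}).
\]
Substitute these two expansions in the second equation of \eqref{eig} and multiply by $\tau$. The result is
\[
\lambda t=mu-2u\sum_iGv(x_i)-\frac{2u}g\sum_{i<l}G(x_i-x_l)-\tau\sum_xv(x)Gv(x)+o(1).
\]
Now $Gv(x)=(2\tau)^{-1/2}(\cG f(x/N)+o(1))$ and $2u/\sqrt{2\tau}\to\gamma$. The lemma follows from \eqref{spec} and Lemma \ref{G}(c).\qed

\section{Proof of Lemma \ref{frac}}\label{fracproof}

Choose $\alpha'>\alpha$ and $0<q<1$ with $\alpha'(1+q)<1$. Fix a site $x$. For $r=2,4,8,\dots$, let $A_r$ be the number of $y\in\cU_t$ with $r/2<|y-x|\le r$. Let $A_1$ be the number with $|y-x|\le1$. Since $(\sum A_r)^q\le\sum A_r^q$, it suffices to prove that
\begin{equation}\label{annulus}
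E(A_r^q;\,x\in\cU_t)\le Cp\,(np)^q(r/N)^c,\qquad r\le N/4 .
\end{equation}
For $r\le N^{(1-\alpha)/2}$ this follows from $A_r\le Cr^2$, $P(x\in\cU_t)\le Cp$ and $np=N^{2-2\alpha+o(1)}$.

For larger $r$, let $\nu$ be the uniform probability measure on the box $\{y:|y-x|\le r\}$, and put
\[
\bar L=\sum_y\nu(y)L^y_t,\qquad g_1=\frac2\pi\log\frac Nr,\qquad g_2=\frac2\pi\log r\asymp g .
\]
Let $S$ be either $\{x\}$, or $\{x,y\}$ with $r/2<|y-x|\le r$. Put $j=|S|$ and $\vartheta=(1+q-j)/g_2$. We claim that
\begin{equation}\label{tilt}
E\big(e^{-\vartheta\bar L};\,S\subseteq\cU_t\big)\le Cp^{1+q}(N/r)^{2\alpha'q(1+q)}.
\end{equation}
Granting this, H\"older's inequality gives
\begin{align*}
E(A_r^q;\,x\in\cU_t)&\le E\big(A_re^{(1-q)\bar L/g_2};\,x\in\cU_t\big)^q\,E\big(e^{-q\bar L/g_2};\,x\in\cU_t\big)^{1-q}\\
&\le Cr^{2q}p^{1+q}(N/r)^{2\alpha'q(1+q)},
\end{align*}
which is \eqref{annulus}.

It remains to prove \eqref{tilt}. Write $\cE(f)=\sum_yf(y)\cL f(y)$, and let $\pi$ be the uniform probability measure on $\T_N$. By the spectral theorem, the left side of \eqref{tilt} is at most $e^{-\tau\Lambda}$, where
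\[
\Lambda=\min\big\{\cE(f)+\vartheta\nu(f^2):\ f=0\text{ on }S,\ \pi(f^2)=1\big\}.
\]
Let $f$ be a minimizer, and put $a=\nu(f)$ and $\bar f=\pi(f)$. The Poincar\'e inequalities on the box and on the torus give
\begin{equation}\label{poinc}
0\le\nu(f^2)-a^2\le C\cE(f),\qquad\bar f^2\ge1-C\cE(f).
\end{equation}

For any signed measure $\varrho$ of total mass zero, $\cE(f)\ge2\varrho(f)-\langle\varrho,G\varrho\rangle$. We take
\[
\varrho=s_1(\pi-\nu)+s_2\sum_{z\in S}(\nu-\delta_z).
\]
By Lemma \ref{G}(b), the quantities $\langle\nu,G\nu\rangle$, $G\nu(z)$ for $z\in S$, and $G(x-y)$ all equal $g_1+O(1)$, while $g=g_1+g_2+O(1)$. Hence
\[
\langle\varrho,G\varrho\rangle\le(g_1+C)s_1^2+j(g_2+C)s_2^2 .
\]
Optimizing over $s_1$ and $s_2$,
\begin{equation}\label{energy}
\cE(f)\ge\frac{(\bar f-a)^2}{g_1+C}+\frac{ja^2}{g_2+C}.
\end{equation}

If $\vartheta<0$ then $j=2$, and \eqref{energy} gives $|\vartheta|a^2\le(\frac12+o(1))\cE(f)$. So in either case $\cE(f)\le4\Lambda$ for large $N$. Since $\vartheta=O(1/g)$ and $g_2\asymp g$, we get from \eqref{poinc} and \eqref{energy}, with larger constants,
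\begin{align*}
\Lambda\ge\Big(1-\frac Cg\Big)\cE(f)+\vartheta a^2&\ge\frac{(\bar f-a)^2}{g_1+C}+\frac{(1+q)a^2}{g_2+C}\\
&\ge\frac{\bar f^2}{g_1+g_2/(1+q)+C}.
\end{align*}
As $\bar f^2\ge1-C\Lambda$, it follows that $\Lambda\ge(1+q)/(g+qg_1+C)$. Therefore
\[
\tau\Lambda\ge(1+q)u-q(1+q)\frac ug\,g_1-C .
\]
For large $N$ we have $ug_1/g\le2\alpha'\log(N/r)$, and \eqref{tilt} follows.\qed

\section{Proof of Lemma \ref{G}}\label{estproof}

The orders in (a) follow from $\lambda_k\asymp|k|^2/N^2$. The bound $g\ge(1-1/n)^2$ follows from $\sum_k\lambda_k=n$ and the Cauchy--Schwarz inequality.

For (b) and (c), write $G(x)=\int_0^\infty(P_s(x)-1/n)\,ds$. Here $P_s$ is the periodization of the transition function $q_s$ of the walk on $\Z^d$. For $s\ge N^2$, the Fourier series gives
\[
|P_s(x)-1/n|\le Cn^{-1}e^{-cs/N^2}.
\]
For $s\le N^2$ we use the standard estimates (see \cite[Chapter 2]{LL})
\begin{gather*}
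q_s(x)\le C(1+s)^{-d/2}e^{-c|x|^2/(s+|x|)},\\
\Big|q_s(x)-\Big(\frac d{2\pi s}\Big)^{d/2}e^{-d\,x\cdot x/2s}\Big|\le Cs^{-(d+2)/2},\qquad s\ge1 .
\end{gather*}
By the first of these, the periodic images of $x$ other than the nearest contribute $O(N^{2-d})$. Thus
\[
G(x)=\int_0^{N^2}q_s(x)\,ds+O(N^{2-d}),
\]
and (b) follows for $d\ge3$.

For $d=2$, the times $s\le(1+|x|)^2$ contribute $O(1)$. For later times, the second estimate allows us to replace $q_s(x)$ by $1/\pi s$, with total error $O(1)$. This gives the rest of (b).

For (c), substitute $s=N^2r$. Then $N^dP_{N^2r}(x)$ converges to the heat kernel of the unit torus at $x/N$, uniformly for $r$ in compact subsets of $(0,\infty)$. When $|x|\ge\delta N$, the bounds above make the contributions of small and large $r$ uniformly small.

In (d) we have $\operatorname{Re}(\lambda_k+\zeta)\ge\lambda_k/2$ and $|\lambda_k+\zeta|\le5$. The first inequality gives the two upper bounds. Together they give $\operatorname{Re}(\lambda_k+\zeta)^{-1}\ge\lambda_k/50$, so that
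\[
\operatorname{Re}\langle f,G_\zeta f\rangle\ge\langle f,\cL f\rangle/50 .
\]
Starting from any site of the support of $f$ and moving in a fixed coordinate direction, one leaves the support within $m$ steps. Hence $\langle f,\cL f\rangle\ge c_m\|f\|_2^2$.\qed

\end{document}
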